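\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathbf n}
\newcommand{\W}{\mathbf W}
\newcommand{\B}{\mathsf B}
\newcommand{\Cl}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Triviality of the 4D Ising and $\phi^4_4$ models\\ in the broken phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest-neighbour Ising model on $\Z^4$ and the lattice $\phi^4_4$ model at an arbitrary fixed coupling. We prove that every scaling limit of the field, normalized by its second moment, is Gaussian, however the temperature and the external field are tuned. This includes limits taken from the phase of broken symmetry, and limits with a nonzero vacuum expectation value. We also prove the triviality bound on the Higgs mass for these models: the renormalized coupling of the broken phase is at most $C(\log 1/m)^{-c}$, where $m$ is the mass in lattice units. The main step is an asymptotically sharp bound on the truncated two-point function below the critical temperature. It is obtained from reflection positivity and a mean-value inequality for random currents.
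\end{abstract}

\section{Introduction}

\subsection{Constructive field theory with a broken symmetry}

Removing the lattice cutoff from a $\phi^4_d$ theory is expected to produce only Gaussian fields when $d\ge4$. Aizenman \cite{Aiz82} and Fr\"ohlich \cite{Fro82} proved this for $d>4$, and Aizenman and Duminil-Copin \cite{ADC} for $d=4$. Panis \cite{Pan23} extended the result to long-range interactions. For small coupling, the renormalization group gives finer information \cite{GK85,BBS14}.

The theorems valid at all couplings concern the symmetric phase. The external field is zero, the critical point is approached from $\beta\le\beta_c$, and the limiting two-point function is required to vanish at infinity. For $\beta\le\beta_c$ in a positive field, the two-point function was recently estimated in \cite{Pan26}.

In particle physics, however, triviality matters mainly in the other phase. There the field has a vacuum expectation value $v$ and excitations of mass $m$, and the strength of the interaction is measured by $m^2/v^2$. Dashen and Neuberger \cite{DN83} argued that this ratio must vanish as the cutoff is removed, which bounds the Higgs mass. For the one-component model, the prediction was worked out by L\"uscher and Weisz \cite{LW88} and has been tested numerically \cite{SW14}. We know of no proof at strong coupling. The arguments of \cite{Aiz82,Fro82,ADC} do not apply, since the tree diagram on which they rest is infinite in the presence of long-range order. Here we settle the question for one-component fields.

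\subsection{Statement of the main results}

Fix a single-site measure, either $\frac12(\delta_{-1}+\delta_1)$ or $e^{-\lambda\phi^4+b\phi^2}d\phi$ with $\lambda>0$ and $b\in\R$. All constants may depend on this choice. Configurations on $\Z^4$ are weighted by
\[
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\phi_x\phi_y+h\sum_x\phi_x\Big),\qquad \beta,h\ge0 .
\]
For $h>0$ let $\av\cdot_{\beta,h}$ be the infinite-volume state. Let $\av\cdot_{\beta,0}$ be its limit as $h\downarrow0$, that is, the plus phase. Set
\[
M(\beta,h)=\av{\phi_0}_{\beta,h},\qquad G_{\beta,h}(x)=\av{\phi_0\phi_x}_{\beta,h}-M(\beta,h)^2 .
\]
We omit $h$ when it is zero. The critical point is $\beta_c=\inf\{\beta:M(\beta)>0\}$. We write $|x|$ for the sup norm, $\Lambda_r=\{x\in\Z^4:|x|\le r\}$, $\phi(f)=\sum_xf(x)\phi_x$ and $G(f,f)=\sum_{x,y}f(x)f(y)G(x-y)$.

For $f\in C_c(\R^4)$ let $f_L(x)=f(x/L)$. The rescaled field is the one used in \cite{ADC}:
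\[
T_{f,L}=\frac{\phi(f_L)}{\sqrt{\Sigma_L}},\qquad \Sigma_L=\Sigma_L(\beta,h)=\av{\phi(\mathbf 1_{\Lambda_L})^2}_{\beta,h}.
\]

\begin{theorem}[Gaussianity in all phases]\label{thm:main}
Let $(\beta_n,h_n)$ be any sequence in $[0,\infty)^2$, let $L_n\to\infty$, and put $\beta_n^*=\min(\beta_n,\beta_c)$. For every $f\in C_c(\R^4)$, the numbers
\[
a_n=\av{T_{f,L_n}}_{\beta_n,h_n},\qquad \sigma_n^2=\frac{G_{\beta_n^*}(f_{L_n},f_{L_n})}{\Sigma_{L_n}(\beta_n,h_n)}
\]
are bounded, and, locally uniformly in $z\in\mathbb C$,
\[
\av{e^{zT_{f,L_n}}}_{\beta_n,h_n}-e^{za_n+z^2\sigma_n^2/2}\longrightarrow0 .
\]
In particular, every subsequential scaling limit is a (possibly degenerate) Gaussian field with constant mean.
\end{theorem}

Thus neither the external field nor the excess $\beta-\beta_c$ leaves a trace on the limit, except through its mean and its normalization.

For $\beta>\beta_c$ and $h=0$, let
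\[
m(\beta)=-\lim_{n\to\infty}\tfrac1n\log G_\beta(n\mathbf e_1),\qquad \chi(\beta)=\sum_xG_\beta(x).
\]
The field strength is $Z_R=m^2\chi$ and the renormalized expectation value is $v_R=M/\sqrt{Z_R}$. Up to a conventional factor $3$, the renormalized coupling of the broken phase is
\[
g_R(\beta)=\frac{m^2}{v_R^2}=\frac{m^4\chi}{M^2},
\]
with the convention that $g_R=0$ if $m=0$. As in \cite{LW88} it is built from the two-point function, but we use the exponential decay rate as the mass.

\begin{theorem}[Triviality bound on the Higgs mass]\label{thm:higgs}
As $\beta\downarrow\beta_c$ we have $m(\beta)\to0$, and there are $c,C>0$ such that
\[
g_R(\beta)\le \frac{C}{(\log 1/m(\beta))^{c}}
\]
for all $\beta>\beta_c$ close enough to $\beta_c$. Moreover, if $\beta_n>\beta_c$, $h_n=0$, and the fields of Theorem~\ref{thm:main} have a non-deterministic limit, then $m(\beta_n)L_n\to0$.
\end{theorem}

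In words, a continuum limit with a finite vacuum expectation value cannot retain a positive Higgs mass.

\paragraph{Scope.} Three questions are not resolved here. We do not treat fields with several components, such as the $O(4)$ field of the Standard Model. We keep the single-site measure fixed, whereas \cite{ADC} lets it vary with the cutoff. Finally, when the expectation value diverges in units of the fluctuations, the limit in Theorem~\ref{thm:main} is a constant. We do not determine the law of the fluctuations obtained in that regime by subtracting the mean and normalizing again.

\subsection{The statistical mechanics perspective}

In a pure phase there is no symmetry to eliminate odd cumulants, and the sign of the fourth cumulant is not known. We therefore avoid higher cumulants below the critical temperature. We use instead that the magnetization is concave in the external field. Its slope at zero is the truncated two-point function. At large fields it lies above the critical magnetization, which is almost linear by \cite{ADC}. If the slope at zero is no larger than the critical slope, concavity forces the response to be linear, and the field is Gaussian.

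This requires a two-point bound with constant exactly one, which is our main estimate.

\begin{theorem}[Two-point bound in the ordered phase]\label{thm:two}
For every nonnegative $f\in C_c(\R^4)$ and every $\varepsilon>0$, there is $L_0$ such that for all $L\ge L_0$, $\beta\ge\beta_c$ and $h\ge0$,
\[
G_{\beta,h}(f_L,f_L)\le G_{\beta_c}(f_L,f_L)+\varepsilon\,\Sigma_L(\beta,h).
\]
\end{theorem}

\paragraph{Organization of the proof.} The argument depends on whether the critical field strength $Z$, defined in \eqref{eq:Z}, is positive. Positivity is expected, and under that assumption Theorem~\ref{thm:two} follows from reflection positivity. We present this conditional proof first. We then treat the case $Z=0$ with random currents, which makes all the results unconditional.

The proof borrows three ideas. The first is the folding of a current across a hyperplane, from \cite{ADTW,DP}. The second is the use of a weighted cluster size as an approximate resolution of the identity, from \cite[Section~6.2]{ADC}. The third is the angular Liouville argument by which Qiu \cite{Qiu} proved rotation invariance of two-point functions in three dimensions.

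\paragraph{Organization of the article.} Section~\ref{sec:prelim} collects known properties of the models. Section~\ref{sec:gauss} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:two}. Section~\ref{sec:cond} contains the conditional proof of Theorem~\ref{thm:two}. Section~\ref{sec:rc} derives the random current inequalities, and Section~\ref{sec:uncond} uses them to remove the condition. Theorem~\ref{thm:higgs} is proved in Section~\ref{sec:higgs}. The appendix treats rotation invariance.

\section{The models and their correlation functions}\label{sec:prelim}

\subsection{The Griffiths--Simon construction and classical facts}

On a finite graph the $\phi^4$ model is the limit, in law and in moments, of Ising ferromagnets \cite{SG73}. Each site $x$ is replaced by a block of $N$ spins $\sigma_{x,i}$ with equal couplings inside the block, and
\begin{equation}\label{eq:GS}
\phi_x=Q\sum_{i=1}^N\sigma_{x,i},\qquad Q\asymp N^{-3/4}.
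\end{equation}
The Ising model is the case $N=Q=1$. Both models satisfy the Griffiths, GHS and Lebowitz inequalities, the Messager--Miracle-Sol\'e (MMS) inequality, and the Lee--Yang theorem.

Write $\chi_r(\beta)=\sum_{x\in\Lambda_r}G_\beta(x)$. We also use the following results.
\begin{itemize}
\item For $\beta<\beta_c$ the susceptibility is finite, and $M(\beta)^2\ge c(\beta-\beta_c)$ for $\beta$ slightly above $\beta_c$ \cite{ABF}.
\item The correlation length $\xi(\beta)$ diverges as $\beta\uparrow\beta_c$, and $\chi_r(\beta_c)\ge cr$ \cite[Section~5]{ADC}.
\item $M(\beta_c)=0$ \cite{ADS,GPPS}. The plus state is right-continuous in $\beta$, so $M(\beta)\to0$ and $G_\beta(x)\to G_{\beta_c}(x)$ as $\beta\downarrow\beta_c$.
\item The zero-field measures on large tori converge to the even mixture of the plus and minus phases \cite{Bod,Rao,GPPS}. Their two-point function therefore converges to
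\[
S_\beta(x,y)=M(\beta)^2+G_\beta(x-y).
\]
\end{itemize}

\subsection{The truncated two-point function}

The function $G_\beta$ is nonnegative, invariant under signed permutations of the coordinates, and reflection positive for the coordinate and diagonal hyperplanes. It satisfies the infrared bound \cite{FSS}
\begin{equation}\label{eq:IR}
0\le\widehat G_\beta(p)\le \frac{C}{\beta\|p\|_2^2}.
\end{equation}
Fix $\beta_1>\beta_c$ such that $G_\beta(0)\ge c$ on $[0,\beta_1]$. The next statement adapts \cite[Section~5.3]{ADC} to truncated correlations.

\begin{proposition}\label{prop:spec}
Let $\beta\in[\beta_c/2,\beta_1]$. There is a nondecreasing function $\zeta_\beta:(0,\pi]\to[0,C]$ such that, for almost every $p$,
\begin{equation}\label{eq:sand}
\widehat G_\beta(p)\le\frac{\zeta_\beta(\|p\|_\infty)}{\|p\|_\infty^2},\qquad
\widehat G_\beta(p)\ge\frac{\zeta_\beta(\|p\|_1)}{\|p\|_1^2}-C\quad\text{if }\|p\|_1\le1 .
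\end{equation}
For $1\le r\le R$ and $|x|\ge r$,
\begin{gather}
c\,r^2\zeta_\beta(1/r)-C\le\chi_r(\beta)\le Cr^2\zeta_\beta(1/r),\label{eq:chizeta}\\
\frac{\chi_R(\beta)}{R^2}\le C\frac{\chi_r(\beta)}{r^2},\qquad
G_\beta(x)\le C\frac{\chi_r(\beta)}{r^2|x|^2}.\label{eq:slide}
\end{gather}
If $\beta>\beta_c$ and $m=m(\beta)>0$, then also
\begin{equation}\label{eq:mchi}
m^2\chi(\beta)\le C(m^2+r^{-2})\chi_r(\beta).
\end{equation}
\end{proposition}

\begin{proof}
First take $h>0$, so that $G=G_{\beta,h}$ is summable by GHS. Reflection positivity through sites and bonds gives, for fixed $p_2,p_3,p_4$,
\begin{equation}\label{eq:KL}
\widehat G(p)=\int_{[0,1)}\frac{1-s^2}{1-2s\cos p_1+s^2}\,d\rho(s),\qquad\rho\ge0 .
\end{equation}
Hence $\widehat G$ decreases in each $|p_i|$, and $\zeta(k)=k^2\widehat G(k\mathbf e_1)$ increases. This gives the upper bound in \eqref{eq:sand}.

Diagonal reflections give a representation of the same form in the variable $(p_1-p_2)/2$, at fixed $p_1+p_2,p_3,p_4$, but with $s\in(-1,1)$. For $\|p\|_1\le1$, the contribution of $s<0$ is at most $\widehat G(p+(\pi,-\pi,0,0))\le C$. For $p_i\ge0$ we obtain $\widehat G(p)\ge\widehat G(p_1+p_2,0,p_3,p_4)-C$. Three such steps give the lower bound. Now let $h\downarrow0$ and extract a limit of $\zeta$ by Helly's theorem. The limit still has $\zeta_\beta(k)/k^2$ nonincreasing.

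Let $\tau_r(x)=\prod_i(1-|x_i|/r)_+$ for integer $r$. Its Fourier transform is nonnegative, has constant integral, is at most $r^4$, and is at least $cr^4$ for $\|p\|_1\le1/r$. Integrating \eqref{eq:sand} against $\widehat\tau_{2r}$ and $\widehat\tau_r$ gives \eqref{eq:chizeta}. Since $\chi_r\ge c$, the first part of \eqref{eq:slide} follows. The MMS inequality gives $G_\beta(x)\le C\chi_{|x|}(\beta)/|x|^4$, and hence the second part.

If $m>0$, then $G_\beta$ is summable by MMS, and the preceding arguments apply directly at $h=0$. In \eqref{eq:KL} with $p_2=p_3=p_4=0$, the measure is supported on $s\le e^{-m}$. Therefore $\chi\le(1+k^2/m^2)\widehat G_\beta(k\mathbf e_1)$. Take $k=1/r$ and use \eqref{eq:chizeta}.
\end{proof}

In particular, in this range of $\beta$ we have $G_\beta(x)\le C(1+|x|)^{-2}$ and $G_\beta(\mathbf 1_{\Lambda_L},\mathbf 1_{\Lambda_L})\asymp L^4\chi_L(\beta)$. We set
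\begin{equation}\label{eq:Z}
z_r(\beta)=\frac{\chi_r(\beta)}{r^2},\qquad Z=\lim_{k\downarrow0}\zeta_{\beta_c}(k).
\end{equation}
By \eqref{eq:chizeta}, $z_r(\beta_c)$ tends to $0$ if $Z=0$, and is bounded below if $Z>0$.

\subsection{The four-point function for $\beta\le\beta_c$}

Let $U_4^\beta\le0$ be the fourth Ursell function at $\beta\le\beta_c$ and $h=0$. The tree diagram bound \cite{Aiz82} states that
\[
|U_4^\beta(x_1,\dots,x_4)|\le C\sum_u\prod_{i=1}^4G_\beta(x_i-u).
\]
Its improvement \cite[Theorems~1.3 and~7.1]{ADC} is the following. If $n\le\xi(\beta)$ and the points are at mutual distances larger than $n$, then the right side may be multiplied by $B_n^{-c}$, where $B_n=\sum_{x\in\Lambda_n}G_\beta(x)^2$. For $\phi^4$, two of the four lines then end at neighbours of $u$, which are summed over.

Let $\U_L(\beta)=\sum_{x_1,\dots,x_4\in\Lambda_L}|U_4^\beta(x_1,\dots,x_4)|$.

\begin{lemma}\label{lem:U}
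There is $c_0\in(0,1]$ such that, for $\beta\in[\beta_c/2,\beta_c]$ and $1\le n\le\min(L,\xi(\beta))$,
\begin{equation}\label{eq:U}
\U_L(\beta)\le CL^4\chi_L(\beta)^4\Big[\big(1+z_n(\beta)^2\log n\big)^{-c_0}+\frac{n^2}{\chi_L(\beta)}\Big].
\end{equation}
Moreover, $\sup_{\beta\le\beta_c}\U_L(\beta)/\Sigma_L(\beta)^2\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $H=G_\beta*\mathbf 1_{\Lambda_L}$. By \eqref{eq:slide}, $H(u)\le C\chi_L\min(1,L^2/|u|^2)$. Thus $\|H\|_q^q\le CL^4\chi_L^q$ for $q=3,4$.

By the improved bound and H\"older's inequality, quadruples at mutual distances larger than $n$ contribute at most $CB_n^{-c}\|H\|_4^4$. By the plain bound, the other quadruples contribute at most $Cn^2\|H\|_3^3$. Applying Cauchy--Schwarz on dyadic shells and then Young's inequality gives $\sum_{2^j\le n}z_{2^j}^2\le CB_n$. With \eqref{eq:slide} this yields $B_n\ge c(1+z_n^2\log n)$, which proves \eqref{eq:U}.

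For $\beta\le\beta_c/2$ the susceptibility is bounded, and the plain bound gives $\U_L/\Sigma_L^2\le CL^{-4}$. For $\beta\in[\beta_c/2,\beta_c]$ it gives $\U_L/\Sigma_L^2\le Cz_L^2$. It remains to consider sequences along which $z_L(\beta)$ stays bounded below. Along such a sequence $\chi_L(\beta)\to\infty$, so $\beta\to\beta_c$ and $\xi(\beta)\to\infty$. Also $z_n\ge cz_L$. Apply \eqref{eq:U} with $n$ fixed, and then let $n\to\infty$.
\end{proof}

\section{From the two-point bound to Gaussianity}\label{sec:gauss}

\begin{lemma}\label{lem:conc}
Let $f\ge0$ be finitely supported on $\Z^4$ and let $\beta^*=\min(\beta,\beta_c)$. Put $F(s)=\log\av{e^{s\phi(f)}}_{\beta,h}$ and $\U(f)=\sum|U_4^{\beta^*}(x_1,\dots,x_4)|\prod_if(x_i)$. For $0<s\le T$,
\[
G_{\beta^*}(f,f)-\frac{T^2\,\U(f)}6-\frac{F'(0)}T\ \le\ \frac{F'(s)-F'(0)}s\ \le\ G_{\beta,h}(f,f).
\]
\end{lemma}

\begin{proof}
By GHS, $F'$ is concave on $[0,\infty)$. This gives the upper bound, and shows that the middle expression is at least $(F'(T)-F'(0))/T$.

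Let $F_*$ be the function $F$ at the parameters $(\beta^*,0)$. Griffiths' inequality gives $F'(T)\ge F_*'(T)$. By the Lee--Yang theorem, $e^{F_*(s)}=e^{\gamma s^2}\prod_j(1+s^2/\alpha_j^2)$ with $\gamma\ge0$ and $\alpha_j$ real \cite{New}. Hence
\[
F_*'(T)=2\gamma T+\sum_j\frac{2T}{\alpha_j^2+T^2}\ge TF_*''(0)-2T^3\sum_j\alpha_j^{-4}
=T\,G_{\beta^*}(f,f)-\frac{T^3}6\U(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:two}]
We drop the index $n$. We have $\Sigma_L(\beta,h)\ge M(\beta,h)^2|\Lambda_L|^2$, and Griffiths' inequality gives $\Sigma_L(\beta,h)\ge\Sigma_L(\beta^*)$. Covering a box by translates of $\Lambda_L$ gives $\Sigma_{rL}(\beta^*)\le C_r\Sigma_L(\beta^*)$. So $a$ and $\sigma^2$ are bounded.

Let $f\ge0$, and apply Lemma~\ref{lem:conc} to $f_L/\sqrt{\Sigma_L}$. The quantity $\U$ tends to $0$ by Lemma~\ref{lem:U}. We may therefore choose $T\to\infty$ with $T^2\U\to0$, and the lower bound in Lemma~\ref{lem:conc} becomes $\sigma^2-o(1)$. The upper bound is at most $\sigma^2+o(1)$. This follows from GHS when $\beta\le\beta_c$, and from Theorem~\ref{thm:two} when $\beta>\beta_c$. Integrating in $s$, we obtain
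\begin{equation}\label{eq:pos}
\log\av{e^{sT_{f,L}}}=sa+\tfrac12s^2\sigma^2+o(1)\qquad(s\ge0).
\end{equation}
The odd moments of $T_{f,L}$ are nonnegative, so $\av{e^{s|T_{f,L}|}}\le2\av{e^{sT_{f,L}}}$ is bounded.

For general $f=f_+-f_-$, the functions $\av{\exp(z_1T_{f_+,L}+z_2T_{f_-,L})}$ are thus locally bounded on $\mathbb C^2$. So are the corresponding Gaussian expressions. By \eqref{eq:pos} applied to $z_1f_++z_2f_-$, their difference tends to $0$ for $z_1,z_2\ge0$. By Vitali's theorem it tends to $0$ locally uniformly on $\mathbb C^2$. Take $z_1=-z_2=z$.
\end{proof}

\section{A conditional proof of the two-point bound}\label{sec:cond}

We begin with reductions which hold for any value of $Z$. By GHS, $G_{\beta,h}\le G_\beta$, and by Griffiths' inequality $\Sigma_L(\beta,h)\ge\Sigma_L(\beta)$. So we may take $h=0$. If $\beta\ge\beta_c+\delta$, then \eqref{eq:IR} gives $G_\beta(f_L,f_L)\le CL^6$, whereas $\Sigma_L\ge c_\delta L^8$. It therefore suffices to prove that, for all sequences $\beta_n\downarrow\beta_c$ and $L_n\to\infty$,
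\begin{equation}\label{eq:goal}
G_{\beta_n}(f_{L_n},f_{L_n})\le G_{\beta_c}(f_{L_n},f_{L_n})+o\big(\Sigma_{L_n}(\beta_c)+M(\beta_n)^2L_n^8\big).
\end{equation}

\begin{proof}[Proof of \eqref{eq:goal} when $Z>0$]
The functions $L_n^2G_{\beta_n}(\lfloor L_nx\rfloor)$ and $L_n^2G_{\beta_c}(\lfloor L_nx\rfloor)$ are bounded by $C|x|^{-2}$. Along a subsequence they converge weakly to functions $\mathcal G$ and $\mathcal G_c$. These limits inherit the lattice symmetries and reflection positivity, so they are radial by Proposition~\ref{prop:rot}. Their Fourier transforms are the weak limits of $L_n^{-2}\widehat G_{\beta_n}(p/L_n)$ and $L_n^{-2}\widehat G_{\beta_c}(p/L_n)$.

Fix a small $k>0$. Since $G_{\beta_n}\to G_{\beta_c}$ pointwise, \eqref{eq:IR} shows that $\widehat G_{\beta_n}\to\widehat G_{\beta_c}$ weakly in $L^1$. Average \eqref{eq:sand} over a ball centred at $\frac32k\mathbf e_1$, let $n\to\infty$, and then shrink the ball. This gives
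\[
\limsup_n\zeta_{\beta_n}(k)\le\zeta_{\beta_c}(2k)+Ck^2 .
\]
Each $\zeta_{\beta_n}$ is nondecreasing and $k$ is arbitrary. Hence \eqref{eq:sand} yields, almost everywhere,
\[
\widehat{\mathcal G}(p)\le\frac Z{\|p\|_\infty^2},\qquad \widehat{\mathcal G}_c(p)\ge\frac Z{\|p\|_1^2}.
\]
Both functions are radial, and the norms $\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|_\infty$ agree on the axes. Therefore
\[
\widehat{\mathcal G}(p)\le \frac{Z}{\|p\|_2^2}\le\widehat{\mathcal G}_c(p).
\]
It follows that $G_{\beta_n}(f_{L_n},f_{L_n})\le G_{\beta_c}(f_{L_n},f_{L_n})+o(L_n^6)$. As $Z>0$, we have $\Sigma_L(\beta_c)\ge cL^6$, and \eqref{eq:goal} follows.
\end{proof}

\section{A mean-value inequality for random currents}\label{sec:rc}

Throughout this section $h=0$ and $\beta$ is arbitrary.

\subsection{Currents and switching}

Consider an Ising ferromagnet on a finite graph with couplings $J_e$. Let $\B$ be a set of vertices, and let $\av\cdot_\B$ be the model on the subgraph induced by $\B$. A current $\n$ assigns a nonnegative integer to each edge. Its weight is $w(\n)=\prod_eJ_e^{\n_e}/\n_e!$, and its sources $\partial\n$ are the vertices of odd degree.

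Let $\W^{A,A'}$ be the measure with weights $w(\n_1)w(\n_2)$ on pairs in which $\n_1$ is a current on the whole graph with sources $A$, and $\n_2$ is a current on the induced subgraph with sources $A'$. We normalize it to have total mass $\av{\sigma_A}\av{\sigma_{A'}}_\B$. Juxtaposition of sources denotes symmetric difference. For $x\in\B$, let $\Cl_x$ be the cluster of $x$ in $\n_1+\n_2$, \emph{using only edges inside} $\B$.

The switching lemma \cite[Lemma~2.2]{ADS} states that, for $x,u\in\B$ and any function $F$ of $\n_1+\n_2$,
\begin{equation}\label{eq:sw}
\W^{A,\emptyset}[F\,\mathbf 1_{u\in\Cl_x}]=\W^{Axu,\,xu}[F].
\end{equation}
If $u,v\notin K$, then summing over $\n_2$ on the edges not touching $K$ gives
\begin{equation}\label{eq:cond}
\W^{A,uv}[\Cl_x=K]=\W^{A,\emptyset}[\Cl_x=K]\,\av{\sigma_u\sigma_v}_{\B\setminus K}.
\end{equation}

We record two consequences. The first is
\begin{equation}\label{eq:one}
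\W^{A,\emptyset}[w\in\Cl_x,\,u\notin\Cl_x]\le\av{\sigma_x\sigma_w}_\B\big(\av{\sigma_A\sigma_x\sigma_w}-\av{\sigma_w\sigma_u}_\B\av{\sigma_A\sigma_x\sigma_u}\big).
\end{equation}
Indeed, by \eqref{eq:sw} the left side equals $\W^{Axw,xw}[w\notin\Cl_u]$. Apply \eqref{eq:cond} to $\Cl_u$ and use Griffiths' inequality. This bounds the left side by $\av{\sigma_x\sigma_w}_\B\W^{Axw,\emptyset}[w\notin\Cl_u]$, which \eqref{eq:sw} evaluates.

The second is the Simon-type bound
\begin{equation}\label{eq:simon}
\av{\sigma_u\sigma_v}_\B-\av{\sigma_u\sigma_v}_{\B\setminus K}\le\sum_{w\in K}\av{\sigma_u\sigma_w}_\B\av{\sigma_w\sigma_v}_\B .
\end{equation}
To see this, use switching for the graphs $\B$ and $\B\setminus K$. The left side is then at most the weight of currents on $\B$ with sources $uv$ which connect $u$ to $K$. Add an independent sourceless current on $\B$, take a union bound over $w\in K$, and switch again.

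The next lemma is a version of \cite[Proposition~A.3]{ADC} for two currents on different graphs. The price of this generality is an error term.

\begin{lemma}\label{lem:three}
For $x,u,v\in\B$ and any vertex $z$,
\begin{multline*}
\W^{xz,\emptyset}[u,v\in\Cl_x]\le\av{\sigma_u\sigma_v}_\B\big(\av{\sigma_x\sigma_u}_\B\av{\sigma_v\sigma_z}+\av{\sigma_x\sigma_v}_\B\av{\sigma_u\sigma_z}\big)\\
+\mathbf 1_{u\ne v}\sum_{w\in\B\setminus\{u,v\}}\av{\sigma_x\sigma_w}_\B\av{\sigma_u\sigma_w}_\B\av{\sigma_v\sigma_w}_\B\min\{D(w,u,v),D(w,v,u)\},
\end{multline*}
where
\[
D(w,u,v)=\big(\av{\sigma_w\sigma_u}-\av{\sigma_w\sigma_u}_\B\big)\av{\sigma_v\sigma_z}+\av{\sigma_w\sigma_v}\av{\sigma_u\sigma_z}+\av{\sigma_u\sigma_v}\av{\sigma_w\sigma_z}.
\]
\end{lemma}

\begin{proof}
The case $u=v$ follows from \eqref{eq:sw}. Otherwise let $A=xzuv$. By \eqref{eq:sw}, the left side equals
\[
\W^{A,uv}[u\in\Cl_x]=\av{\sigma_u\sigma_v}_\B\av{\sigma_A}-\W^{A,uv}[u,v\notin\Cl_x].
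\]
By \eqref{eq:cond}, this is
\[
\av{\sigma_u\sigma_v}_\B\,\W^{A,\emptyset}[u\in\Cl_x\text{ or }v\in\Cl_x]
+\sum_{K\not\ni u,v}\W^{A,\emptyset}[\Cl_x=K]\big(\av{\sigma_u\sigma_v}_\B-\av{\sigma_u\sigma_v}_{\B\setminus K}\big).
\]
A union bound and \eqref{eq:sw} give the first term of the claim. By \eqref{eq:simon}, the sum over $K$ is at most
\[
\sum_{w\ne u,v}\av{\sigma_u\sigma_w}_\B\av{\sigma_w\sigma_v}_\B\,\W^{A,\emptyset}[w\in\Cl_x;\ u,v\notin\Cl_x].
\]
Now apply \eqref{eq:one} with either $u$ or $v$, and bound $\av{\sigma_w\sigma_u\sigma_v\sigma_z}$ by Lebowitz's inequality.
\end{proof}

\subsection{Reflecting a source}

Take the graph to be a large torus whose sites are replaced by the blocks \eqref{eq:GS}. Let $\B$ be the union of the blocks over $\Lambda_R$. Let $\Theta$ be the set of the eight reflections in the hyperplanes $\{x_i=\pm(R+1)\}$. They preserve the index within a block.

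\begin{lemma}\label{lem:refl}
For $x,y\in\B$ and $K\subset\B$ with $y\notin K$,
\[
\W^{xy,\emptyset}[\Cl_x=K]\le\sum_{\theta\in\Theta}\W^{x\,\theta y,\emptyset}[\Cl_x=K].
\]
\end{lemma}

\begin{proof}
Fix $\n_2$, and fix $\n_1$ on the edges inside $\B$ that touch $K$. These values determine whether $\Cl_x=K$; suppose that it holds. The rest of $\n_1$ is a current $\n$ on the graph with those edges deleted. There is a set $A\subset K$, determined by the fixed values, such that the source constraint reads $\partial\n=Ay$ on the left and $\partial\n=A\,\theta y$ on the right.

If $\partial\n=Ay$, then $\n$ connects $y$ to $A$. No remaining edge inside $\B$ touches $K$, so the connecting path leaves $\B$. Let $\mathsf E$ be the set of remaining edges with an endpoint in $\B$. Then $\n$ connects $y$, using edges of $\mathsf E$, to the hyperplane $\mathbb H_\theta$ of some $\theta\in\Theta$.

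Fix $\theta$. The edges of $\theta\mathsf E$ have not been deleted and are disjoint from $\mathsf E$. Form the folded current $\mathbf m=\n|_{\mathsf E}+\theta(\n|_{\theta\mathsf E})$. View it as a multigraph in which each edge is labelled by the side it comes from. If $\mathbf m$ connects $y$ to $\mathbb H_\theta$, choose a connecting path which depends only on $\mathbf m$, and exchange the labels along it. This is a weight-preserving involution on labelled multigraphs. Since the endpoint of the path is fixed by $\theta$, it changes the sources of $\n$ by exactly $\{y,\theta y\}$.

Thus the currents with sources $Ay$ that connect $y$ to $\mathbb H_\theta$ within $\mathsf E$ have total weight at most that of the currents with sources $A\,\theta y$. Sum over $\theta$ and over the fixed values.
\end{proof}

\subsection{The inequality}

We return to the field $\phi$ on $\Z^4$. Let $\Gamma(x,y)$ be its two-point function in $\Lambda_R$ with free boundary conditions. Put $S=S_\beta$ and
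\[
E(x,y)=S(x,y)-\Gamma(x,y),\qquad \bar E(x,y)=\sum_{\theta\in\Theta}S(x,\theta y).
\]

\begin{proposition}[Mean-value inequality]\label{prop:mv}
For $x,y\in\Lambda_R$,
\begin{equation}\label{eq:Ebar}
0\le E(x,y)\le\bar E(x,y).
\end{equation}
There is a constant $\kappa$, depending only on the single-site measure, such that for every $a:\Lambda_R\to[0,\infty)$,
\begin{equation}\label{eq:mv}
E(0,y)\le\sum_ua_u\Gamma(0,u)E(u,y)+\sum_{\theta\in\Theta}\sqrt{S(0,\theta y)\,V(\theta y)} .
\end{equation}
Here all sums over vertices are over $\Lambda_R$, and
\begin{align*}
V(z)&=S(0,z)-2\sum_ua_u\Gamma(0,u)S(u,z)+2\sum_{u,v}a_ua_v\Gamma(0,u)\Gamma(u,v)S(v,z)+\mathcal R(z),\\
\mathcal R(z)&=\kappa\sum_{\substack{u,v,w\\|u-w|\le|v-w|}}a_ua_v\Gamma(0,w)\Gamma(u,w)\Gamma(v,w)\\[-2ex]
&\hspace{9em}\times\big[\bar E(w,u)S(v,z)+S(w,v)S(u,z)+S(u,v)S(w,z)\big].
\end{align*}
\end{proposition}

\begin{proof}
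Only two-point functions appear. It therefore suffices to work on a torus with blocks of size $N$, with $\kappa$ independent of $N$, and then pass to the limit.

For constituent spins $x,y\in\B$, \eqref{eq:sw} gives
\[
\W^{xy,\emptyset}[y\notin\Cl_x]=\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_y}_\B .
\]
By Lemma~\ref{lem:refl}, this is at most $\sum_\theta\av{\sigma_x\sigma_{\theta y}}$. Summing over the two blocks proves \eqref{eq:Ebar}.

Put $q=QN$ and $\mu^z=Q^2\sum_{i,j}\W^{(0,i)(z,j),\emptyset}$. This measure has mass $S(0,z)$. Let $\Cl$ be the cluster of the source $(0,i)$, and define
\[
\mathbf N=\frac{q^2}N\sum_{u}a_u\sum_{k=1}^N\mathbf 1_{(u,k)\in\Cl}.
\]
Let $\mathcal A$ be the event that the second source is not in $\Cl$. Since $1\le\mathbf N+|1-\mathbf N|$ and $\mathbf N$ is a function of $\Cl$, Lemma~\ref{lem:refl} gives
\[
E(0,y)=\mu^y[\mathcal A]\le\mu^y[\mathbf N\mathbf 1_{\mathcal A}]+\sum_\theta\mu^{\theta y}\big[|1-\mathbf N|\big].
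\]

The spins of a block are exchangeable. Hence $\av{\phi_x\sigma_{u,k}}=S(x,u)/q$ for every $k$. Also, the correlation of two distinct constituent spins over $u$ and $v$ is at most $S(u,v)/q^2$. The same statements hold in $\B$, with $\Gamma$ in place of $S$.

Therefore \eqref{eq:one} bounds $\mu^y[\mathbf N\mathbf 1_{\mathcal A}]$ by the first term of \eqref{eq:mv}. By \eqref{eq:sw}, $\mu^z[\mathbf N]=\sum_ua_u\Gamma(0,u)S(u,z)$. By Lemma~\ref{lem:three}, $\mu^z[\mathbf N^2]$ is at most the sum of the last two terms of $V(z)$. In the error term of that lemma we select the entry of the minimum according to which of $u,v$ is closer to $w$, and use the constituent form of \eqref{eq:Ebar}. The resulting prefactor is
\[
2\,(q^2/N)^2\,N^3\,q^{-8}=2N/q^4,
\]
which is bounded by \eqref{eq:GS}. Thus $\mu^z[(1-\mathbf N)^2]\le V(z)$, and Cauchy--Schwarz completes the proof.
\end{proof}

\section{Unconditional proof of the two-point bound}\label{sec:uncond}

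In this section and the next, we write
\[
G=G_{\beta_c},\quad\chi_r=\chi_r(\beta_c),\quad z_r=z_r(\beta_c),\quad M=M(\beta),\quad t=\beta-\beta_c>0 .
\]
The notation $o(\cdot)$ refers to $\beta\downarrow\beta_c$. Let $\ell=\ell(\beta)$ be the least positive integer with $\chi_\ell/\ell^4\le M^2$. This is the scale at which the magnetization becomes comparable to the critical fluctuations. We have $\ell\to\infty$ and
\begin{equation}\label{eq:ell}
M^2\asymp\chi_\ell/\ell^4,\qquad t\chi_\ell\le CM^2\chi_\ell\asymp z_\ell^2 .
\end{equation}
If $Z=0$, the last quantity tends to $0$.

\subsection{Two preliminary estimates}

\begin{lemma}\label{lem:box}
Suppose that $R=R(\beta)$ satisfies $t\chi_{2R}\to0$, and let $G^R=G\mathbf 1_{\Lambda_{2R}}$. There is $\omega:\Z^4\to[0,\infty)$ with $\|\omega\|_1=o(1)$ such that, for $x,y\in\Lambda_R$ and $s=|x-y|$,
\[
\Gamma(x,y)\le(G^R+\omega*G^R)(x-y),\qquad \Gamma(x,y)\le \frac{C\chi_s}{(1+s)^4}.
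\]
\end{lemma}

\begin{proof}
Let $J$ be the adjacency kernel. Lebowitz's inequality gives $\partial_\beta\Gamma\le\Gamma J\Gamma$ entrywise, and $\Gamma\le G$ at $\beta_c$. Comparison with the solution of $X'=XJX$ gives the first bound, with $\omega=\sum_{j\ge1}(tG^R*J)^{*j}$. Note that $\|tG^R*J\|_1=8t\chi_{2R}$.

The $j$th term of $G^R+\omega*G^R$ has $j+1$ factors $G^R$. One of them must cover a distance at least $(s-j)/(j+1)$. By MMS, that term is at most $C(j+1)^5(8t\chi_{2R})^j\chi_s/(1+s)^4$. Sum over $j$.
\end{proof}

\begin{lemma}\label{lem:apriori}
For any value of $Z$, and $\beta$ close to $\beta_c$, we have $\chi_\ell(\beta)\le C\chi_\ell$. Consequently,
\begin{equation}\label{eq:far}
G_\beta(x)\le CM^2\ell^2/|x|^2\qquad\text{for }|x|\ge\ell .
\end{equation}
\end{lemma}

\begin{proof}
If $Z>0$, then $\chi_\ell(\beta)\le C\ell^2\le C\chi_\ell$. If $Z=0$, take $R=A_0\ell$ with $A_0$ a large constant. Lemma~\ref{lem:box} applies by \eqref{eq:ell}. Sum the inequality $G_\beta(y)\le\Gamma(0,y)+\bar E(0,y)$ over $y\in\Lambda_\ell$ and use \eqref{eq:slide}:
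\[
\chi_\ell(\beta)\le2\chi_{2R}+C\ell^4M^2+CA_0^{-2}\chi_\ell(\beta).
\]
For $A_0$ large, the last term is absorbed on the left. The other two terms are $O(\chi_\ell)$. Finally, \eqref{eq:far} follows from \eqref{eq:slide} and \eqref{eq:ell}.
\end{proof}

\subsection{The case $Z=0$}

\begin{proposition}\label{prop:zero}
Suppose that $Z=0$, and let $\varepsilon>0$. For $\beta$ close enough to $\beta_c$, and every finitely supported $f\ge0$,
\[
G_\beta(f,f)\le(1+\varepsilon)G(f,f)+\varepsilon M^2\|f\|_1^2 .
\]
\end{proposition}

This implies \eqref{eq:goal} when $Z=0$, and so completes the proofs of Theorems~\ref{thm:two} and~\ref{thm:main}.

\begin{proof}
Fix a large number $A$ and a large integer $k$. Constants $C$ do not depend on them, but $o(\cdot)$ may.

\emph{Step 1: scales and weights.} Let $r_0=\ell$, and let $r_{j+1}$ be the least integer with $\chi_{r_{j+1}}\ge A\chi_{r_j}$. By \eqref{eq:slide},
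\[
\chi_{r_{j+1}}\le CA\chi_{r_j},\qquad r_{j+1}^2\ge cAr_j^2 .
\]
Take $R=r_{k+1}$. Then $\chi_{2R}=O(\chi_\ell)$, so $M^2\chi_{2R}\to0$ by \eqref{eq:ell}, and Lemma~\ref{lem:box} applies. In particular $\Gamma\le G+e$, where $e=\omega*G^R$ satisfies $\|e\|_1=o(\chi_\ell)$.

For $y\in\Lambda_{r_k}$ and $w\in\Lambda_R$ we have $|w-\theta y|\ge R/2$. So \eqref{eq:far} gives
\begin{equation}\label{eq:flat}
M^2\le S(w,\theta y)\le(1+C/A)M^2,\qquad \bar E(w,y)\le CM^2 .
\end{equation}

With $\tau_r$ as in the proof of Proposition~\ref{prop:spec}, define
\[
a^j=\frac{\tau_{r_j}}{\sum_u\tau_{r_j}(u)G(u)},\qquad a=\frac1k\sum_{j=1}^ka^j,\qquad P^j=G*a^j .
\]
Then $a^j\le C/\chi_{r_j}$ and $\|a^j\|_1\le Cr_j^4/\chi_{r_j}$. The function $P^j$ is positive definite, so $P^j\le P^j(0)=1$. By \eqref{eq:slide}, $P^j(u)\le Cr_j^2/|u|^2$ for $|u|\ge2r_j$.

\emph{Step 2: the first moment.} Griffiths' inequality and \eqref{eq:Ebar} at $\beta_c$ give $\Gamma(0,u)\ge G(u)-\sum_\theta G(\theta u)$. By \eqref{eq:slide}, $G(\theta u)\le C\chi_{r_j}/(r_j^2R^2)$ for each $j\le k$. Hence
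\begin{equation}\label{eq:m1}
1-C/A\le\sum_ua_u\Gamma(0,u)\le1+o(1).
\end{equation}

\emph{Step 3: the main part of the second moment.} Put $I_{ij}=\sum_ua^i_uG(u)P^j(u)$. We always have $I_{ij}\le1$. If $i>j$, split the sum at $|u|=A^{1/4}r_j$. The inner part is at most $C\chi_{A^{1/4}r_j}/\chi_{r_i}\le CA^{-1/2}$. On the outer part, $P^j\le CA^{-1/2}$. Therefore
\begin{equation}\label{eq:m2}
2\sum_{u,v}a_ua_v\Gamma(0,u)\Gamma(u,v)\le\frac2{k^2}\sum_{i,j}I_{ij}+o(1)\le1+\frac1k+CA^{-1/2}+o(1).
\end{equation}

\emph{Step 4: the error term.} Let $z=\theta y$ with $y\in\Lambda_{r_k}$. In the sum defining $\mathcal R(z)$ we have $|v-w|\ge|u-v|/2$. By \eqref{eq:flat} and $G_\beta(x)\le C(1+|x|)^{-2}$, the bracket in $\mathcal R(z)$ is at most
\[
CM^2\big[M^2+(1+|u-v|)^{-2}\big].
\]
Since $\sum_ua_u\Gamma(u,w)\le2$, the first part contributes at most $CM^4\chi_{2R}=o(M^2)$.

For the second part, Lemma~\ref{lem:box} and $Z=0$ give $\Gamma(u,w)\le\eta(|u-w|)(1+|u-w|)^{-2}$. Here $\eta$ is bounded, does not depend on $\beta$, and tends to $0$ at infinity. In four dimensions,
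\[
\sum_{|u|\le|v|}(1+|u|)^{-2}(1+|u-v|)^{-2}\le C,
\]
and the terms with $u$ in a fixed finite set vanish as $|v|\to\infty$. It follows that
\[
\sum_{u:\,|u-w|\le|v-w|}\Gamma(u,w)(1+|u-v|)^{-2}\le\delta(|v-w|),
\]
where $\delta$ is bounded and tends to $0$ at infinity. Because $\chi_\ell\to\infty$ and $\sum_v\Gamma(v,w)=O(\chi_\ell)$, we get $\sum_v\Gamma(v,w)\delta(|v-w|)=o(\chi_\ell)$, uniformly in $w$. Also $a\le C/\chi_\ell$ and $\sum_w\Gamma(0,w)=O(\chi_\ell)$. So the second part contributes $o(M^2)$ as well.

Together with \eqref{eq:flat}, \eqref{eq:m1} and \eqref{eq:m2}, this proves
\begin{equation}\label{eq:V}
V(\theta y)\le\big(k^{-1}+CA^{-1/2}+o(1)\big)M^2\qquad(y\in\Lambda_{r_k}).
\end{equation}

\emph{Step 5: conclusion.} Let $\rho=A^{1/8}\ell$, which is at most $r_k$, and let $|y|\le\rho$. If $|u|\ge2\rho$, then \eqref{eq:far} gives $E(u,y)\le S(u,y)\le(1+CA^{-1/4})M^2$. If $|u|<2\rho$, then $E(u,y)\le CM^2$ by \eqref{eq:Ebar} and \eqref{eq:flat}. Moreover,
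\[
\sum_{|u|<2\rho}a_u\Gamma(0,u)\le\frac{C\chi_{2\rho}}{A\chi_\ell}+o(1)\le CA^{-3/4}+o(1).
\]
Inserting these bounds, \eqref{eq:m1} and \eqref{eq:V} in \eqref{eq:mv} gives
\[
E(0,y)\le(1+\varepsilon')M^2,\qquad\varepsilon'=CA^{-1/4}+Ck^{-1/2}+o(1).
\]
Since $G_\beta(y)=\Gamma(0,y)+E(0,y)-M^2$, we obtain
\[
G_\beta(y)\le(G+\omega*G)(y)+\varepsilon'M^2 .
\]
For $|y|>\rho$ the same inequality follows directly from \eqref{eq:far}. Finally, $\widehat G\ge0$ implies $(\omega*G)(f,f)\le\|\omega\|_1G(f,f)$. Choose $A$ and $k$ large, and then $\beta$ close to $\beta_c$.
\end{proof}

\section{The bound on the Higgs mass}\label{sec:higgs}

\begin{proof}[Proof of Theorem~\ref{thm:higgs}]
We may assume that $m=m(\beta)>0$. Put $n=\lfloor\chi_\ell^{1/4}\rfloor$ and $K=(1+z_\ell^2\log n)^{c_0}$. Since $c\ell\le\chi_\ell\le C\ell^2$, \eqref{eq:ell} gives $\log n\asymp\log\ell\asymp\log(1/M)$. As $z_\ell\le C$ and $c_0\le1$,
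\begin{equation}\label{eq:zK}
\frac{z_\ell^2}K\le\frac C{(\log1/M)^{c_0}} .
\end{equation}

For $L\ge\ell$, Lemma~\ref{lem:U} at $\beta_c$ gives $\U_L\le CL^4\chi_L^4/K$. Here we used $z_n\ge cz_\ell$ and $n^2/\chi_L\le\chi_\ell^{-1/2}\le C/K$. Apply Lemma~\ref{lem:conc} to $f=\mathbf 1_{\Lambda_L}$ and optimize over $T$:
\[
|\Lambda_L|\,\chi(\beta)\ge G_\beta(f,f)\ge G(f,f)-2\big(\U_LM^2|\Lambda_L|^2\big)^{1/3}
\ge L^4\chi_L\Big(c-C\big(M^2\chi_L/K\big)^{1/3}\Big).
\]
Thus there is $c_1>0$ such that $\chi(\beta)\ge c\chi_L$ whenever $L\ge\ell$ and $M^2\chi_L\le c_1K$. By \eqref{eq:ell} and \eqref{eq:zK}, this condition holds at $L=\ell$ when $\beta$ is close to $\beta_c$. Take the largest $L$ for which it holds. Since $\chi_{L+1}\le C\chi_L$, we obtain
\begin{equation}\label{eq:Mchi}
M^2\chi(\beta)\ge cK .
\end{equation}

In particular $\chi_\ell/\chi(\beta)\le Cz_\ell^2/K\to0$. By \eqref{eq:mchi} and Lemma~\ref{lem:apriori},
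\[
m^2\chi(\beta)\le Cm^2\chi_\ell+Cz_\ell .
\]
The first term on the right can be absorbed on the left, so $m^2\chi(\beta)\le Cz_\ell$. Combining this with \eqref{eq:zK} and \eqref{eq:Mchi} gives
\begin{equation}\label{eq:final}
g_R=\frac{(m^2\chi(\beta))^2}{M^2\chi(\beta)}\le\frac C{(\log1/M)^{c_0}},\qquad
(m\ell)^2\le\frac{C\chi_\ell}{\chi(\beta)}\le\frac C{(\log1/M)^{c_0}} .
\end{equation}
So $m\to0$. If $m\ge M^2$, then $\log(1/M)\ge\frac12\log(1/m)$, and the bound on $g_R$ follows. If $m<M^2$, then $g_R\le Cm^2/M^2\le Cm$, and it follows again.

Finally, suppose that the limit in Theorem~\ref{thm:main} is not deterministic. Then $\sigma_n^2$ is bounded below for some $f$, so $M(\beta_n)^2\le C\chi_{L_n}/L_n^4$. This forces $\beta_n\to\beta_c$. By \eqref{eq:slide} and \eqref{eq:ell} it also forces $L_n\le C\ell(\beta_n)$. The second bound in \eqref{eq:final} gives $m(\beta_n)L_n\to0$.
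\end{proof}

\appendix
\section{Appendix: rotation invariance of limiting covariances}

The following statement is a four-dimensional counterpart of a theorem of Qiu \cite{Qiu}. The last step of the proof is his.

\begin{proposition}\label{prop:rot}
Let $\mathcal G$ be a measurable function on $\R^4$ with $0\le\mathcal G(x)\le C|x|^{-2}$. Suppose that it is invariant under signed permutations of the coordinates, and that $\mathcal G(x-y)$ is reflection positive for the hyperplanes $\{x_i=0\}$ and $\{x_i=\pm x_j\}$. Then $\mathcal G$ is radial.
\end{proposition}

\begin{proof}
Let $e$ be a unit normal to one of these hyperplanes. Reflection positivity gives a positive measure $\nu_e$ on $[0,\infty)\times e^\perp$ such that
\[
\mathcal G(se+y)=\int e^{-sE+ip\cdot y}\,d\nu_e(E,p),\qquad s>0,\ y\perp e ;
\]
see \cite[Chapter~6]{GJ}. We use the continuous version of $\mathcal G$ on $\R^4\setminus\{0\}$ which this defines. Put $\nu=\nu_{\mathbf e_1}$.

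We first show that $|p_2|\le E$ for $\nu$-almost every $(E,p)$. Consider
\[
F(u,w)=\mathcal G\Big(\mathbf e_1+u\,\frac{\mathbf e_1+\mathbf e_2}2+w\,\frac{\mathbf e_1-\mathbf e_2}2\Big),\qquad u,w>0 .
\]
By the two diagonal representations, $F$ extends holomorphically to the right half-plane in either variable when the other is positive, and these extensions are bounded by a constant. Apply the Bernstein--Siciak cross theorem \cite{JP} in the variables $\log u$ and $\log w$. It shows that $F$ extends holomorphically to $\{|\arg u|+|\arg w|<\pi/2\}$, with the same bound.

For complex $y$ with $|y|<s$, the point $(s+y,s-y)$ lies in this domain. Hence $y\mapsto\mathcal G((1+s)\mathbf e_1+y\mathbf e_2)$ is holomorphic in the disc $|y|<s$, with a bound independent of $s$. On the real axis this function is the Fourier transform of a positive measure. Therefore
\[
\int e^{-(1+s)E+\eta p_2}\,d\nu\le C\qquad\text{for real }|\eta|<s .
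\]
Letting $s\to\infty$ with $\eta/s$ fixed proves the claim.

Now fix $r>0$ and $x_3,x_4$, and let $\Phi(\alpha)=\mathcal G(r\cos\alpha,r\sin\alpha,x_3,x_4)$. For $\alpha=\alpha_1+i\alpha_2$ with $|\alpha_1|\le\pi/3$, the integrand representing $\Phi$ has modulus
\[
\exp\big(-r\cos\alpha_1\,(E\cosh\alpha_2+p_2\sinh\alpha_2)\big)\le\exp\big(-\tfrac12rEe^{-|\alpha_2|}\big).
\]
So $\Phi$ is holomorphic in the interior of this strip, and
\[
|\Phi(\alpha)|\le\mathcal G\big(\tfrac12re^{-|\alpha_2|}\mathbf e_1\big)\le Cr^{-2}e^{2|\alpha_2|}.
\]
Since $\Phi$ has period $\pi/2$, it extends to an entire function with the same growth. Its Fourier modes are $e^{4ij\alpha}$ with $j\in\Z$, and the growth bound excludes every $j\ne0$. Thus $\mathcal G$ is invariant under rotations in each coordinate plane. These rotations generate $SO(4)$.
\end{proof}

\end{document}
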